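\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.4cm]{geometry}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{rema}{Remark}[section]
\numberwithin{equation}{section}
\allowdisplaybreaks
\def\R{\mathbb R}
\def\p{\partial}
\def\e{\varepsilon}
\def\vr{\varrho}
\def\vt{\vartheta}
\def\dv{\operatorname{div}}
\def\bm{\mathbf m}
\def\one{\mathbf 1}
\def\la{\langle}
\def\ra{\rangle}

\begin{document}
\title{The sharp stability threshold for the 3D compressible MHD equations near a background magnetic field}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine how large a perturbation of a uniform magnetic field a compressible fluid in $\R^3$ can absorb when all viscosity and resistivity coefficients are of order $\e\to0$. Without a background field, the stability threshold in Sobolev spaces is $\e$. We prove that a background field raises it to $\e^{7/12}$. Perturbations below this size generate global solutions whose norm never exceeds a fixed multiple of the initial norm. Above this size the amplification is unbounded. There is one exception: when the sound speed equals the Alfv\'en speed, the sharp exponent is $1/2$. The exponent $7/12$ comes from the cusps of the slow magnetosonic wave front. The proof combines a dispersive estimate with a null structure, which removes the interactions of the non-dispersive waves that travel together along the field.
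\end{abstract}

\tableofcontents

\section{Introduction}

An ambient magnetic field makes a conducting fluid more resistant to disturbances; see \cite{Dav}. In most plasmas the viscosity and the resistivity are both very small. It is therefore natural to measure the effect of the field by the size of the disturbances that remain harmless as the dissipation disappears. We study this question for the compressible magnetohydrodynamic (MHD) system in $\R^3$,
\begin{equation}\label{mhd}
\left\{\begin{aligned}
&\p_t\rho+\dv(\rho u)=0,\\
&\rho(\p_tu+u\cdot\nabla u)-\e\mathcal L_1u+\nabla P(\rho)=B\cdot\nabla B-\tfrac12\nabla|B|^2,\\
&\p_tB+u\cdot\nabla B-\e\mathcal L_2B=B\cdot\nabla u-B\dv u,\qquad \dv B=0 .
\end{aligned}\right.
\end{equation}
Here $0<\e\le1$, the pressure $P$ is smooth, and the sound speed $c=\sqrt{P'(1)}$ is positive. The dissipation may be anisotropic:
\[
\mathcal L_1=\sum_{i,j}\mu_{ij}\p_i\p_j+\lambda\nabla\dv,\qquad \mathcal L_2=\sum_{i,j}\nu_{ij}\p_i\p_j,
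\]
where $(\mu_{ij})$ and $(\nu_{ij})$ are fixed positive definite matrices and $\lambda\ge0$. We perturb the steady state $(1,0,B^*)$, where $B^*$ is a constant vector, and write
\[
\vr=\rho-1,\qquad b=B-B^*,\qquad U=(c\vr,u,b).
\]
Then \eqref{mhd} takes the form
\begin{equation}\label{sym}
\p_tU+\sum_{j}A^j(U)\p_jU=\e\,(0,\rho^{-1}\mathcal L_1u,\mathcal L_2b),\qquad U|_{t=0}=U_0,\quad \dv b_0=0 .
\end{equation}
With $S(U)=\operatorname{diag}(P'(\rho)/(c^2\rho),\rho I,I)$, the matrices $S(U)A^j(U)$ are symmetric.

Our starting point is the work of Gao, Hu, Peng and Wu \cite{GHPW}. They let the viscosity in two directions and the resistivity in one direction tend to zero, and they prove that $B^*$ is stable, uniformly in this limit. The terms $\p_1^2u$, $\nabla\dv u$ and $(\p_1^2+\p_2^2)B$ keep unit strength in their system. In \eqref{mhd} no dissipation survives. The size of the perturbation must then shrink with $\e$, and the question is how fast.

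For an integer $m\ge3$ set
\[
\|U\|_{m,\e}=\|U\|_{H^m}+\e\|\nabla^{m+1}U\|_{L^2}.
\]
The classical energy method \cite{MN,Kaw} gives stability for data of size $\e$, whether or not $B^*$ vanishes. Our first result shows that the field allows much larger data.

\begin{theo}\label{thm1}
Let $m\ge3$, and let
\[
\alpha=1\ \text{ if } B^*=0,\qquad \alpha=\tfrac7{12}\ \text{ if } 0<|B^*|\ne c,\qquad \alpha\in(\tfrac12,1)\ \text{ be arbitrary if } |B^*|=c .
\]
There are constants $\delta_0,C>0$, independent of $\e\in(0,1]$, with the following property. If $U_0\in H^{m+1}$, $\dv b_0=0$ and
\begin{equation}\label{small}
\|U_0\|_{m,\e}\le\delta_0\,\e^{\alpha},
\end{equation}
then \eqref{sym} has a unique global solution $U\in C([0,\infty);H^{m+1})$, and
\begin{equation}\label{bound}
\sup_{t\ge0}\|U(t)\|_{m,\e}^2+\e\int_0^\infty\|\nabla U\|_{H^m}^2\,dt\le C\|U_0\|_{m,\e}^2 .
\end{equation}
\end{theo}

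The second result shows that none of these exponents can be lowered. Put
\[
\alpha_*=1\ \text{ if } B^*=0,\qquad \alpha_*=\tfrac7{12}\ \text{ if } 0<|B^*|\ne c,\qquad \alpha_*=\tfrac12\ \text{ if } |B^*|=c .
\]

\begin{theo}\label{thm2}
Let $m\ge3$. If $B^*\ne0$, assume that $P''(1)+2P'(1)\ge0$. For every $L\ge1$ there are $C_L,\e_L>0$ with the following property. For each $\e\le\e_L$ there exist $U_0\in H^\infty$ with $\dv b_0=0$ and a time $T_\e\le C_L/\e$ such that the solution of \eqref{sym} is smooth on $[0,T_\e]$ and
\[
0<\|U_0\|_{H^{m+1}}\le C_L\,\e^{\alpha_*},\qquad \|\nabla U(T_\e)\|_{L^2}\ge L\,\|U_0\|_{H^{m+1}} .
\]
In particular, Theorem \ref{thm1} is false for every $\alpha<\alpha_*$, whatever the constants $\delta_0$ and $C$.
\end{theo}

\begin{rema}
The condition on $P$ holds for all laws $P=a\rho^\gamma$ with $a,\gamma>0$. The normalization in \cite{GHPW}, namely $P=\rho^3/3$ and $|B^*|=1$, is the exceptional case $|B^*|=c$. The case $B^*=0$ of Theorem \ref{thm1} is classical and is included for comparison.
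\end{rema}

\begin{rema}
Theorem \ref{thm2} gives unbounded amplification. It does not assert growth to size one. We leave open whether Theorem \ref{thm1} holds at the endpoint $\alpha=1/2$ when $|B^*|=c$. Both theorems concern unweighted Sobolev data and dissipation coefficients of the same order. They neither contain nor follow from the results of \cite{GHPW}.
\end{rema}

Theorem \ref{thm1} is equivalent to a large data result at fixed viscosity.

\begin{coro}\label{cor}
Let $B^*\neq0$, let $\alpha$ be as in Theorem \ref{thm1}, and let $\mathcal A\ge1$. Consider \eqref{mhd} with $\e=1$ and pressure $\mathcal A^2P$. There is $\delta_0'>0$, independent of $\mathcal A$, such that the solution is global whenever $\dv B_0=0$ and
\[
\|(\mathcal A(\rho_0-1),\,u_0,\,B_0-\mathcal AB^*)\|_{H^4}\le\delta_0'\,\mathcal A^{1-\alpha}.
\]
\end{coro}

Indeed, $(\rho,u/\mathcal A,B/\mathcal A)(t/\mathcal A,x)$ solves \eqref{mhd} with $\e=1/\mathcal A$. Thus, at a fixed ratio of the sound speed to the Alfv\'en speed, a strong field makes arbitrarily large and ill-prepared data globally regular. For $|B^*|\ne c$ the admissible size grows like $\mathcal A^{5/12}$.

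\medskip
We now recall earlier work. For incompressible ideal MHD, Bardos, Sulem and Sulem \cite{BSS} proved global stability of a background field under localized perturbations. Their argument uses the fact that only counter-propagating Alfv\'en waves interact. It was made uniform in the dissipation in \cite{HXY,CL,WZ}, for equal or nearly equal viscosity and resistivity. In a compressible fluid there are also fast and slow magnetosonic waves, and these do interact with themselves.

The global results for compressible MHD near a background field that we know of keep some dissipation of unit strength. See \cite{Kaw,UKS} for full dissipation, \cite{WW,WZhai,GHPW2} for partial dissipation, and \cite{GHPW,GWX} for estimates that are uniform in some of the coefficients. Stability thresholds have been studied extensively for shear flows; see \cite{BGM} and, with a magnetic field, \cite{Liss}. To our knowledge, the threshold of a uniform field in a compressible fluid has not been determined before.

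Several of our tools come from elsewhere. The geometry of magnetosonic wave fronts, including the cusps, is classical \cite{Lig}. The use of dispersion to enlarge the basin of stability of a viscous flow is familiar from rotating fluids \cite{CDGG}. Our function space is a Bourgain space \cite{Bou} adapted to the dissipation, in the spirit of \cite{MR}, and we estimate convolutions by the Cauchy--Schwarz method of \cite{Tao}. Theorem \ref{thm2} uses weakly nonlinear geometric optics \cite{HK} and the uniform estimates of \cite{KM}. The new points are the weighted decay estimate of Lemma \ref{disp} and the null bound of Lemma \ref{null}, which fit together to cover all interactions of the six wave families.

\medskip
We write $\|\cdot\|$ for the $L^2(\R^3)$ norm, $\la y\ra=(1+y^2)^{1/2}$, $D=-i\nabla$, $\Lambda=|D|$ and $x_h=(x_1,x_2)$. The constants in $\lesssim$ and $\sim$ do not depend on $\e$, on time or on frequencies. After a rotation and a change of the time unit we may assume that
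\[
B^*=e_3\qquad\text{or}\qquad B^*=0 .
\]

Section \ref{s2} describes the strategy. Theorem \ref{thm1} is proved in Section \ref{s3} and Theorem \ref{thm2} in Section \ref{s4}. The standard facts we use are listed in the appendix.

\section{Main difficulties and strategy of the proof}\label{s2}

The dissipation acts on the time scale $1/\e$. A perturbation of size $\delta\gg\e$ changes by a factor of order one in the much shorter time $1/\delta$, unless the waves separate from each other. The main difficulty is that the Alfv\'en waves do not disperse at all, and the slow waves stop dispersing as their frequency becomes perpendicular to $B^*$.

\smallskip
\textbf{Step 1: Dispersion.} We give each wave a weight $w$. It is $|\omega(\xi)|/|\xi|$ for a magnetosonic wave with dispersion relation $\omega$, and it is zero for an Alfv\'en wave. With this weight the linear flow decays like $t^{-\sigma}$. For $c\ne1$ the slow branch has a simple inflection, and $\sigma=5/6$. For $c=1$ the inflection disappears, and every $\sigma<1$ is allowed. The resulting threshold exponent is $1-\sigma/2$.

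\smallskip
\textbf{Step 2: Null structure.} Consider three interacting waves with group velocities $v_0,v_1,v_2$. We show that their normalized interaction coefficient is at most a constant times
\[
w_0+|v_0-v_1|^{1/2}+|v_0-v_2|^{1/2}.
\]
The first term is the weight required in Step 1. The other two are the weights for which a bilinear $L^2_{t,x}$ estimate holds without any transversality assumption. This controls the frequencies below $1/\e$. Higher frequencies are strongly damped and are handled by the energy method.

\smallskip
\textbf{Step 3: Optimality.} At the inflection, a slow wave packet of dimensions $1\times\e^{-1/3}\times\e^{-1/2}$ keeps its shape up to times of order $1/\e$. If its amplitude is $M\e$ with $M$ large, it follows the inviscid Burgers equation and steepens. Its Sobolev norm is of order $M\e\cdot\e^{-5/12}=M\e^{7/12}$.

\section{Global regularity below the threshold}\label{s3}

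The function $U(\e t,\e x)$ solves \eqref{sym} with $\e=1$. We take $\e=1$ until the end of this section. Set $\sigma=2(1-\alpha)\in[0,1)$ and fix
\begin{equation}\label{param}
s_*=\frac{1+\sigma}2=\frac32-\alpha,\qquad \theta=\frac{s_*}m,\qquad \frac{1+\sigma}4<\beta<\frac12 .
\end{equation}
Let $\bm=\rho u$ and $W=(c\vr,\bm,b)$. Then
\begin{equation}\label{cons}
\p_tW+iH(D)W-\mathcal DW=\mathcal Q(W,W)+\dv\mathcal C(W)-(0,\mathcal L_1(\vr u),0).
\end{equation}
Here $\mathcal DW=(0,\mathcal L_1\bm,\mathcal L_2b)$, and $\mathcal C$ is smooth with $\mathcal C(W)=O(|W|^3)$. The real symmetric matrix $H(\xi)=\sum_j\xi_jA^j(0)$ is given by
\begin{equation}\label{H}
H(\xi)W=\big(c\,\xi\cdot\bm,\ (c^2\vr+B^*\!\cdot b)\xi-(B^*\!\cdot\xi)b,\ (\xi\cdot\bm)B^*-(B^*\!\cdot\xi)\bm\big),
\end{equation}
and $\mathcal Q$ is the symmetric bilinear operator with
\begin{equation}\label{Q}
\mathcal Q(W,W)=\Big(0,\ \dv(b\otimes b-\bm\otimes\bm)-\tfrac12\nabla\big(P''(1)\vr^2+|b|^2\big),\ \operatorname{curl}(\bm\times b-\vr\,\bm\times B^*)\Big).
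\end{equation}

For a function $f(t,x)$ with space-time Fourier transform $\tilde f(\tau,\xi)$, define
\[
\|f\|_X=\big\||\xi|\,\mathsf M^\beta\tilde f\big\|_{L^2_{\tau,\xi}},\qquad
\|f\|_{X'}=\big\||\xi|^{-1}\mathsf M^{-\beta}\tilde f\big\|_{L^2_{\tau,\xi}},\qquad
\mathsf M=\big\la|\xi|^{-2}(\tau+H(\xi))\big\ra .
\]
These norms are dual to each other, and
\begin{equation}\label{embed}
\|\nabla f\|_{L^2_{t,x}}\lesssim\|f\|_X,\qquad \|f\|_{X'}\lesssim\|\Lambda^{-1}f\|_{L^2_{t,x}} .
\end{equation}
Let $\one_t$ be the indicator function of the time interval $[0,t]$, and let $W^\ell=\one_{\{|D|\le1\}}W$. For $s\in\{0,m\}$ put
\begin{gather*}
Y_s(T)=\sup_{t\le T}\big(\|\Lambda^sW^\ell(t)\|+\|\one_t\Lambda^sW^\ell\|_X\big),\\
Z(T)=\sup_{t\le T}\|\nabla^{m+1}U(t)\|+\|\one_T\nabla^{m+1}U\|_{L^2_{t,x}},\\
\mathcal E_s=Y_s+Z,\qquad \eta=\mathcal E_0^{1-\theta}\mathcal E_m^{\theta},\qquad
\mathcal I_0=\|U_0\|_{H^{m+1}},\qquad \mathcal I_m=\|\nabla^mU_0\|_{H^1}.
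\end{gather*}
If $f$ has spectrum in $|\xi|\le1$, then $\|f\|_X\lesssim\|f\|_{H^\beta_tL^2_x}$. Since $\beta<1/2$ and $W^\ell\in C^1_tL^2_x$, the quantities $Y_s$ are finite and continuous in $T$, and $Y_s(0)=\|\Lambda^sW^\ell(0)\|$.

\begin{prop}\label{main}
There are $\eta_0,C_0>0$ with the following property. If $U\in C([0,T];H^{m+1})$ solves \eqref{sym} with $\e=1$ and
\begin{equation}\label{assume}
\eta(T)+\|U\|_{L^\infty([0,T]\times\R^3)}\le\eta_0,
\end{equation}
then $\mathcal E_s(T)\le C_0\mathcal I_s$ for $s=0,m$, and $\|U\|_{L^\infty([0,T]\times\R^3)}\le C_0\eta(T)$.
\end{prop}

In Sections \ref{geo}--\ref{sn} we assume that $B^*=e_3$.

\subsection{Geometry of the linear waves}\label{geo}

Let $\vt\in[0,\pi]$ be the angle between $\xi$ and $e_3$. Set
\[
q_\pm=(1+c^2\pm2c\cos\vt)^{1/2},\qquad p_\pm=\tfrac12(q_+\pm q_-),\qquad R=q_+q_- .
\]
These are smooth functions on $[0,\pi]$, also when $c=1$. We have $p_+\sim1$ and $p_-=c\cos\vt/p_+$.

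The matrix $H(\xi)$ annihilates $(0,0,\xi)$ and preserves the orthogonal complement $\{\xi\cdot b=0\}$. On that complement it has six eigenvalues, which we call \emph{branches}:
\[
\pm\xi_3\ \text{ (Alfv\'en)},\qquad \pm|\xi|p_+\ \text{ (fast)},\qquad \pm|\xi|p_-\ \text{ (slow)}.
\]
The Alfv\'en eigenvectors are $(0,\mp y,y)$ with $y$ parallel to $e_3\times\xi$. The fast and slow branches, called magnetosonic, are the roots of
\begin{equation}\label{quartic}
\omega^4-(1+c^2)|\xi|^2\omega^2+c^2|\xi|^2\xi_3^2=0 .
\end{equation}
The six branches are distinct when $\xi_h\ne0$ and $\xi_3\ne0$. A \emph{wave} is a branch $\omega$ together with such a frequency $\xi$. It has a real unit eigenvector $r$, a bounded group velocity $v=\nabla\omega(\xi)$, and a weight
\[
w=0\ \text{ for Alfv\'en waves},\qquad w=|\omega|/|\xi|\ \text{ for magnetosonic waves}.
\]
Thus $w\sim1$ for fast waves and $w\sim|\cos\vt|$ for slow waves.

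For $\omega=|\xi|p$ with $p=p_\pm$, the group velocity has radial horizontal component $v_r=p\sin\vt+p'\cos\vt$ and vertical component $v_3=p\cos\vt-p'\sin\vt$. Let $\kappa=p+p''$ and $c_T=c/\sqrt{1+c^2}$. Note that $c_T<\min(1,c)$.

\begin{lemm}\label{geom}
For the magnetosonic branches the following hold.
\begin{enumerate}
\item[(i)] $|v_r|=w^3\sin\vt/R$. In particular $|v_r|\gtrsim w^3\sin\vt$, and $|v_r|=w^3/2$ if $c=1$.
\item[(ii)] If $c=1$ or the branch is fast, then $|\kappa|\gtrsim w$. If $c\ne1$ and the branch is slow, there is $\vt_*\in(0,\pi/2)$ such that $\kappa$ has simple zeros at $\vt_*$ and $\pi-\vt_*$, and $|\kappa|\gtrsim w$ outside any neighborhood of these two points.
\item[(iii)] On the branch $\pm|\xi|p_-$ we have $|v\mp c_Te_3|\sim w^2$ for small $w$.
\end{enumerate}
\end{lemm}

\begin{proof}
For (i), differentiate \eqref{quartic} with respect to $|\xi_h|$ at $|\xi|=1$. Use the identities $(1+c^2)\omega^2-c^2\xi_3^2=\omega^4$ and $|2\omega^2-1-c^2|=R$. If $c=1$, then $R=2\sin\vt$.

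For (ii), differentiating $q_\pm^2$ twice gives $q_\pm+q_\pm''=\frac14\big(3q_\pm+(1-c^2)^2q_\pm^{-3}\big)$. Hence $\kappa\ge\frac34p_+$ on the fast branch. On the slow branch,
\begin{equation}\label{kappa}
\kappa=\frac{p_-}4\Big(3-(1-c^2)^2\,\frac{2(1+c^2)+R}{R^3}\Big).
\end{equation}
The bracket equals $3$ if $c=1$. Let $c\neq1$. As $\vt$ goes from $0$ to $\pi/2$, the function $R$ increases from $|1-c^2|$ to $1+c^2$, with $R'>0$ in the interior. The bracket has positive derivative with respect to $R$. It is negative at $R=|1-c^2|$ and positive at $R=1+c^2$. This proves (ii).

For (iii), we have $v=c_Te_3$ at $\vt=\pi/2$ on the branch $|\xi|p_-$. Moreover $v_3'=-\kappa\sin\vt$, and $\kappa/\cos\vt\sim1$ near $\pi/2$ by \eqref{kappa}. So $|v_3-c_T|\sim w^2$, while $|v_r|\lesssim w^3$.
\end{proof}

\subsection{Weighted dispersive estimate}

Recall that $\sigma=5/6$ if $c\ne1$, and that $\sigma<1$ if $c=1$.

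\begin{lemm}\label{disp}
Let $\omega$ be a magnetosonic branch and $\chi\in C_c^\infty(0,\infty)$. Then
\[
I(t,x):=\int_{\R^3}e^{i(x\cdot\xi-t\omega(\xi))}\,w(\xi)^2\chi(|\xi|)\,d\xi\qquad\text{satisfies}\qquad |I(t,x)|\lesssim\la t\ra^{-\sigma}.
\]
\end{lemm}

\begin{proof}
By symmetry we may take $\omega=|\xi|p(\vt)$ and $t\ge2$. In spherical coordinates the azimuthal integral produces the Bessel function $J_0(|\xi||x_h|\sin\vt)$. Write $J_0(y)=\sum_\pm e^{\pm iy}j_\pm(y)$, where $|y^l\p_y^lj_\pm(y)|\lesssim\la y\ra^{-1/2}$ for $l\le2$. Integrating by parts twice in $|\xi|$, we obtain
\begin{equation}\label{Ibound}
|I|\lesssim\sum_\pm\int_0^\pi\frac{w^2\sin\vt}{\la|x_h|\sin\vt\ra^{1/2}\,\la\phi\ra^{2}}\,d\vt,\qquad \phi=x_3\cos\vt\pm|x_h|\sin\vt-tp(\vt).
\end{equation}
The phase satisfies
\begin{equation}\label{phi}
\phi\sin\vt+\phi'\cos\vt=\pm|x_h|-tv_r,\qquad \phi+\phi''=-t\kappa .
\end{equation}
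By Lemma \ref{alg}, each set considered below is a union of a bounded number of intervals and points, uniformly in $(t,x)$.

\emph{The set where $|x_h|\le t|v_r|/2$.} We use \eqref{phi}, Lemma \ref{geom}(i) and $|\cos\vt|\lesssim w$. They show that at each point either $|\phi|\gtrsim tw^3$ or $|\phi'|\gtrsim tw^2\sin\vt$. The contribution of this set is therefore at most a constant times
\[
\int_0^\pi w^2\la tw^3\ra^{-2}d\vt+t^{-1}\int_0^\pi|\phi'|\la\phi\ra^{-2}d\vt\lesssim t^{-1}.
\]

\emph{The set where $|x_h|>t|v_r|/2$.} By Lemma \ref{geom}(i), the integrand in \eqref{Ibound} is at most a constant times $t^{-1/2}w^{1/2}\la\phi\ra^{-2}$. Near $\vt_*$ and $\pi-\vt_*$, when these points exist, we have $|\phi'|+|\phi'''|\ge t|\kappa'|\gtrsim t$. Lemma \ref{alg} then bounds the contribution by $t^{-1/2}t^{-1/3}$.

Away from these points, split the range according to the dyadic size $\bar w$ of $w$. For $\bar w\ge1/t$ we have $|\phi|+|\phi''|\gtrsim t\bar w$. The contribution is thus $O(t^{-1/2}\bar w^{1/2}(t\bar w)^{-1/2})=O(t^{-1})$, and there are $O(\log t)$ such scales. The part where $w\lesssim1/t$ contributes $O(t^{-1})$.

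Altogether $|I|\lesssim t^{-1}\log t$, with the additional term $t^{-5/6}$ on the slow branch when $c\ne1$.
\end{proof}

For a scalar function attached to a branch $\omega$, we define the $X$ norm with $\omega(\xi)$ in place of $H(\xi)$. We say that a function has \emph{frequency $k$} if its spectrum lies in $k/2<|\xi|\le k$.

\begin{lemm}\label{stri}
If $f$ is attached to any branch and has frequency $k$, then
\[
\|w(D)f\|_{L^2_tL^\infty_x}\lesssim k^{s_*}\|f\|_X,\qquad \|f\|_{L^4_tL^2_x}\lesssim k^{-1/2}\|f\|_X .
\]
\end{lemm}

\begin{proof}
The first estimate is trivial for Alfv\'en branches. For the others we use the $TT^*$ argument. Let $\chi\ge0$ equal $1$ on $[1/2,1]$. It suffices to show that convolution with the kernel whose Fourier transform is
\[
k^{-2}w^2\chi(|\xi|/k)\,\la k^{-2}(\tau+\omega)\ra^{-2\beta}
\]
maps $L^2_tL^1_x$ to $L^2_tL^\infty_x$ with norm $O(k^{2s_*})$. This kernel is a constant times $G(k^2t)\,k^3I(kt,kx)$, where $G$ is the Bessel kernel of order $2\beta$, so $|G(t)|\lesssim|t|^{2\beta-1}e^{-|t|/2}$. Since $2\beta>\sigma$, Lemma \ref{disp} bounds its $L^1_tL^\infty_x$ norm by a constant times
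\[
k^{3-\sigma}\int|G(k^2t)|\,|t|^{-\sigma}dt\lesssim k^{1+\sigma}=k^{2s_*}.
\]
The second estimate follows from the embedding $\dot H^{1/4}_tL^2_x\subset L^4_tL^2_x$ applied to $e^{it\omega(D)}f$, because $\beta>1/4$.
\end{proof}

\subsection{Null structure}\label{sn}

Take three waves whose frequencies add up to zero. Two of them, $(\xi',r')$ and $(\xi'',r'')$, are inputs, and the third, $(\xi^o,r^o)$, is the output. Define the interaction coefficient $\mathfrak n$ by
\[
\mathcal Q(e^{ix\cdot\xi'}r',e^{ix\cdot\xi''}r'')\cdot e^{ix\cdot\xi^o}r^o=i|\xi^o|\,\mathfrak n .
\]
Since $\mathcal Q$ is in divergence form, $|\mathfrak n|\lesssim1$.

\begin{lemm}\label{null}
Label the three waves by $0,1,2$ in any order, and let $w_j$ and $v_j$ be their weights and group velocities. Then
\[
|\mathfrak n|\lesssim d:=w_0+|v_0-v_1|^{1/2}+|v_0-v_2|^{1/2}.
\]
\end{lemm}

\begin{proof}
We may assume that $d$ is small. Then wave $0$ is an Alfv\'en wave or a slow wave with small weight. By Lemma \ref{geom}(iii), there is $v_*\in\{\pm e_3,\pm c_Te_3\}$ with $|v_j-v_*|\lesssim d^2$ for $j=0,1,2$. In particular all three horizontal group velocities are $O(d^2)$. By Lemma \ref{geom}(i), each magnetosonic wave among the three is of one of two types:
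\begin{itemize}
\item[(a)] it is slow with small $w$, and its group velocity is close to $\pm c_Te_3$;
\item[(b)] $c\ne1$, $\sin\vt\lesssim d^2$, and its group velocity is close to $\pm e_3$ or $\pm ce_3$.
\end{itemize}
By \eqref{H}, every eigenvector satisfies $\xi\cdot\bm=\omega\vr$. So the gradient term in \eqref{Q} contributes to $\mathfrak n$ at most
\begin{equation}\label{grad}
C\,|\xi^o\cdot\bm^o|/|\xi^o|=C\,|\omega^o|\,|\vr^o|/|\xi^o| .
\end{equation}

\emph{Case $v_*=\pm e_3$.} Let $E=\{(0,\mp y,y):y\perp e_3\}$. Each wave is either an Alfv\'en wave with $r\in E$ or a wave of type (b). In the second case normalize $|\xi|=1$, so that $\xi=\bar\xi+O(d^2)$ with $\bar\xi\in\{e_3,-e_3\}$. By homogeneity $\omega=v\cdot\xi=v_*\cdot\bar\xi+O(d^2)$. Hence
\[
(H(\bar\xi)-v_*\cdot\bar\xi)\,r=O(d^2).
\]
Since $c\ne1$, the kernel of the fixed matrix $H(\bar\xi)-v_*\cdot\bar\xi$ is exactly $E$. Thus all three eigenvectors lie within $O(d^2)$ of $E$.

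In particular $\vr^o=O(d^2)$, which controls \eqref{grad}. The other terms in \eqref{Q} vanish on $E$, because there $b\otimes b=\bm\otimes\bm$, $\bm\times b=0$ and $\vr=0$. Their polarizations therefore vanish on $E\times E$, and $|\mathfrak n|\lesssim d^2$.

\emph{Case $v_*=\pm c_Te_3$.} All three waves are of type (a). By Lemma \ref{geom}(iii), each has $|\omega|+|\xi_3|\lesssim d|\xi|$. This controls \eqref{grad}.

A slow eigenvector is orthogonal to both Alfv\'en eigenvectors, so $\bm_h$ and $b_h$ are parallel to $\xi_h$. The relations $\xi\cdot\bm=\omega\vr$ and $\xi\cdot b=0$ then give $|\bm_h|+|b_h|\lesssim d$. Up to errors of size $O(d)$, we may thus assume that $\bm$ and $b$ are parallel to $e_3$ for both inputs. For such fields the curl term in \eqref{Q} vanishes, and
\[
\dv(b\otimes b-\bm\otimes\bm)=\p_3(b_3^2-\bm_3^2)\,e_3 .
\]
This term contributes $O(|\xi_3^o|/|\xi^o|)=O(d)$.
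\end{proof}

\subsection{Trilinear estimate}

From now on both $B^*=e_3$ and $B^*=0$ are allowed. The letters $k$ and $K$ denote numbers of the form $2^{-j}$ with $j\ge0$.

\begin{lemm}\label{tri}
Let $f',f'',h$ have frequencies $k',k'',k^o$, and let the magnetic components of $f'$ and $f''$ be divergence free. Let $k$ and $K$ be the smallest and the largest of $k',k'',k^o$. Then
\[
\Big|\iint\mathcal Q(f',f'')\cdot h\,dx\,dt\Big|\lesssim\frac{k^o}{K}\,k^{s_*}\,\|f'\|_X\|f''\|_X\|h\|_X .
\]
\end{lemm}

\begin{proof}
The magnetic component of $\mathcal Q$ is divergence free, so we may assume the same for $h$. Decompose the three functions along the eigenvectors of $H(\xi)$. This gives finitely many triples of scalar functions $f_0,f_1,f_2$, attached to branches $\omega_0,\omega_1,\omega_2$. We label them so that $f_0$ has frequency $k$. The integral vanishes unless $f_1$ and $f_2$ have frequencies comparable to $K$. Let $F_j$ be the function with $\tilde F_j=|\tilde f_j|$, and normalize $\|f_j\|_X=\|F_j\|_X=1$. We must prove that
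\begin{equation}\label{goal}
\int_\Sigma|\mathfrak n|\,\tilde F_0\tilde F_1\tilde F_2\lesssim K^{-1}k^{s_*},
\end{equation}
where $\Sigma$ is the set on which the three space-time frequencies add up to zero.

If $B^*=0$, then $s_*=1/2$ and we use only $|\mathfrak n|\lesssim1$. Bernstein's inequality gives $\|F_0\|_{L^2_tL^\infty_x}\lesssim k^{1/2}$. The second estimate of Lemma \ref{stri} holds with the same proof, and \eqref{goal} follows from H\"older's inequality.

Now let $B^*=e_3$, and apply Lemma \ref{null}. By Lemma \ref{stri},
\[
\int_\Sigma w_0\,\tilde F_0\tilde F_1\tilde F_2\lesssim\|w(D)F_0\|_{L^2_tL^\infty_x}\|F_1\|_{L^4_tL^2_x}\|F_2\|_{L^4_tL^2_x}\lesssim k^{s_*}K^{-1}.
\]
By symmetry it remains to treat the weight $|v_0-v_1|^{1/2}$.

For $i,j\ge0$ put $L_0=2^ik^2$ and $L_1=2^jK^2$. Let $\tilde F_{0,i}$ be the restriction of $\tilde F_0$ to $\la k^{-2}(\tau+\omega_0)\ra\sim2^i$, and let $\tilde F_{1,j}$ be the restriction of $\tilde F_1$ to $\la K^{-2}(\tau+\omega_1)\ra\sim2^j$. Their $L^2$ norms satisfy
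\[
\|\tilde F_{0,i}\|_{L^2}\lesssim2^{-i\beta}k^{-1},\qquad \|\tilde F_{1,j}\|_{L^2}\lesssim2^{-j\beta}K^{-1},\qquad \|\tilde F_2\|_{L^2}\lesssim K^{-1}.
\]
Write $L_{\min}$ and $L_{\max}$ for the smaller and the larger of $L_0,L_1$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{cs}
\int_\Sigma|v_0-v_1|^{1/2}\tilde F_{0,i}\tilde F_{1,j}\tilde F_2\lesssim\mathcal J^{1/2}\,2^{-(i+j)\beta}k^{-1}K^{-2},
\end{equation}
where
\[
\mathcal J=L_{\min}\,\sup_{\tau,\zeta}\int_{|\xi|\le k}|\nabla\Phi(\xi)|\,\one_{\{|\Phi(\xi)+\tau|\le CL_{\max}\}}\,d\xi,\qquad \Phi(\xi)=\omega_0(\xi)+\omega_1(\zeta-\xi).
\]
Here the factor $L_{\min}$ comes from integrating in the time frequency of the wave $0$, and we have used that $\nabla\Phi=v_0-v_1$.

The function $\Phi$ is Lipschitz. By Lemma \ref{alg}, its restriction to any line has a bounded number of intervals of monotonicity. Integrating $|\p_l\Phi|$ first in $\xi_l$, for $l=1,2,3$, we see that the last integral is $O(k^2L_{\max})$. It is also $O(k^3)$. Since $L_{\max}\ge2^{(i+j)/2}k^2$,
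\[
\mathcal J\lesssim k^2L_0L_1\,(k/L_{\max})^{1-\sigma}\lesssim k^{3+\sigma}K^2\,2^{(i+j)(1+\sigma)/2}.
\]
The right side of \eqref{cs} is therefore at most a constant times
\[
k^{s_*}K^{-1}\,2^{(i+j)\left(\frac{1+\sigma}4-\beta\right)} .
\]
This is summable in $i$ and $j$ by \eqref{param}.
\end{proof}

Let $f$ have spectrum in $|\xi|\le1$ and a divergence free magnetic component, and let $f_k$ be its part of frequency $k$. Then, for $s\ge0$,
\begin{equation}\label{bil}
\|\Lambda^s\one_{\{|D|\le1\}}\mathcal Q(f,f)\|_{X'}\lesssim\Big(\sum_kk^{s_*}\|f_k\|_X\Big)\|\Lambda^sf\|_X .
\end{equation}
To see this, note that complex conjugation preserves the $X$ norm, because $H$ is real and odd. By symmetry we may restrict to inputs with $k'\le k''$, and then $k^o\le2k''$. By duality and Lemma \ref{tri}, the part of $\Lambda^s\mathcal Q(f_{k'},f_{k''})$ of frequency $k^o$ has $X'$ norm at most a constant times
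\[
(k^o/k'')^{1+s}\,(k')^{s_*}\|f_{k'}\|_X\,\|\Lambda^sf_{k''}\|_X .
\]
Summing in $k'$ and applying Schur's test in $(k^o,k'')$ gives \eqref{bil}.

\subsection{Low frequency estimate}

\begin{lemm}\label{lin}
Let $f\in C^1([0,T];L^2)$ have spectrum in $|\xi|\le1$, and let $\p_tf+iH(D)f-\mathcal Df=F$. Then, for $t\le T$,
\[
\|f(t)\|+\|\one_tf\|_X\lesssim\|f(0)\|+\|\one_tF\|_{X'} .
\]
\end{lemm}

\begin{proof}
Write $\hat f=(f^0,f^1,f^2)\in\mathbb C\times\mathbb C^3\times\mathbb C^3$. Following \cite{Kaw,UKS}, define a Hermitian matrix $\mathsf G(\xi)=I+O(|\xi|)$ by
\[
(\mathsf G\hat f,\hat f)=|\hat f|^2+c_1\operatorname{Re}(i\xi f^0,f^1).
\]
The matrix $H$ is Hermitian, and $\mathcal D$ dissipates $|\xi|^2|(f^1,f^2)|^2$. When $F=0$ and $|\xi|\le1$,
\[
\tfrac{d}{dt}\operatorname{Re}(i\xi f^0,f^1)\le-\tfrac c2|\xi|^2|f^0|^2+C|\xi|^2|(f^1,f^2)|^2 .
\]
Hence, for small $c_1>0$ and some $c_2>0$,
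\[
\tfrac d{dt}(\mathsf G\hat f,\hat f)+c_2|\xi|^2|\hat f|^2\le2\operatorname{Re}(\hat F,\mathsf G\hat f).
\]
The eigenvalues of $\mathsf M(\tau,\xi)$ differ by a factor of at most $C|\xi|^{-1}$. Since $\mathsf G-I=O(|\xi|)$ and $\beta<1$, the operator $\mathsf G(D)$ is bounded on functions in $X$ with spectrum in $|\xi|\le1$. With $g=\one_tf$, we obtain
\begin{equation}\label{en}
\|f(t)\|^2+\|\nabla g\|_{L^2_{t,x}}^2\lesssim\|f(0)\|^2+\|\one_tF\|_{X'}\|g\|_X .
\end{equation}
On the whole time axis $g$ satisfies
\[
(\p_t+iH(D))g=\delta_{\{0\}}f(0)-\delta_{\{t\}}f(t)+\mathcal Dg+\one_tF,
\]
where $\delta_{\{0\}}$ and $\delta_{\{t\}}$ are Dirac masses in time. We also have
\[
|\xi|\,|\mathsf M^\beta\tilde g|\le|\xi|\,|\tilde g|+|\xi|^{-1}|\mathsf M^{\beta-1}(\tau+H)\tilde g| .
\]
Since $\beta<1/2$, we have $\mathsf M^{\beta-1}\le\mathsf M^{-\beta}$ and $\int|\xi|^{-2}|\mathsf M^{\beta-1}|^2d\tau\lesssim1$. Therefore
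\[
\|g\|_X\lesssim\|\nabla g\|_{L^2_{t,x}}+\|f(0)\|+\|f(t)\|+\|\one_tF\|_{X'} .
\]
Together with \eqref{en}, this proves the lemma.
\end{proof}

We now assume \eqref{assume}, and all norms in time are taken over $[0,T]$. By Lemma \ref{moser},
\begin{equation}\label{equiv}
\|\nabla^j(W-U)\|\lesssim\|U\|_{L^\infty}\|\nabla^jU\|,\qquad\text{so that}\qquad\|\nabla^jW\|\sim\|\nabla^jU\|\qquad(0\le j\le m+1).
\end{equation}
Splitting $W$ at frequency $1$, we find
\begin{equation}\label{control}
\|\nabla^sU\|_{L^\infty_tL^2_x}+\|\nabla^{s+1}U\|_{L^2_{t,x}}\lesssim\mathcal E_s\qquad(s=0,m).
\end{equation}
Recall that $\mathcal E_m\le\mathcal E_0$ and $0<s_*<1$. Interpolation gives
\begin{equation}\label{eta}
\sup_{t\le T}\Big(\|\nabla U(t)\|_{H^m}+\sum_kk^{s_*}\|\one_tW_k\|_X\Big)\lesssim\eta .
\end{equation}
Since $m\ge3$, it follows that $\|U\|_{W^{2,\infty}}$, $\|W\|_{L^6}$, $\|W\|_{L^\infty}$ and $\|W^\ell\|_{L^\infty}$ are all $O(\eta)$.

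\begin{lemm}\label{low}
Under \eqref{assume}, we have $Y_s\lesssim\mathcal I_s+\eta\,\mathcal E_s$ for $s=0,m$.
\end{lemm}

\begin{proof}
Apply Lemma \ref{lin} to $\Lambda^sW^\ell$, using \eqref{cons}. By \eqref{bil} and \eqref{eta}, the term $\mathcal Q(W^\ell,W^\ell)$ contributes $O(\eta Y_s)$. For the other terms we use the second inequality in \eqref{embed}.

The rest of the quadratic term is $\mathcal Q(W-W^\ell,W+W^\ell)$. It is in divergence form and is projected to $|\xi|\le1$. Its contribution is at most a constant times
\[
\|W-W^\ell\|_{L^2_{t,x}}\|W+W^\ell\|_{L^\infty_{t,x}}\lesssim\eta Z .
\]
Next, write $\mathcal C(W)=\sum W_iW_j\,g_{ij}(W)$ with $g_{ij}(0)=0$. Lemma \ref{moser} gives
\begin{gather*}
\|\nabla^s\mathcal C(W)\|\lesssim\|W\|_{L^6}^2\|\nabla^sW\|_{L^6}\lesssim\eta^2\|\nabla^{s+1}U\|,\\
\|\Lambda^{s-1}\mathcal L_1(\vr u)\|\lesssim\eta\|\nabla^{s+1}U\| .
\end{gather*}
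By \eqref{control}, both terms contribute $O(\eta\,\mathcal E_s)$.
\end{proof}

\subsection{Highest order estimate}

\begin{lemm}\label{high}
Under \eqref{assume}, with $\eta_0$ small, we have $Z\lesssim\mathcal I_m+Y_m$.
\end{lemm}

\begin{proof}
Let $\mathcal F_1=\sum_{|\gamma|=m+1}\int S(U)\p^\gamma U\cdot\p^\gamma U\,dx$. We perform the symmetric energy estimate for \eqref{sym}. The matrix $S$ depends only on $\rho$, so $|\p_tS|+|\nabla(SA^j)|\lesssim|\nabla U|\lesssim\eta$. By Lemma \ref{moser},
\begin{gather*}
\|[\p^\gamma,A^j(U)]\p_jU\|\lesssim\eta\|\nabla^{m+1}U\|,\\
\|[\p^\gamma,\rho^{-1}]\mathcal L_1u\|\lesssim\eta\big(\|\nabla^{m+2}u\|+\|\nabla^{m+1}\vr\|\big).
\end{gather*}
Hence, for some $c_3>0$,
\begin{equation}\label{F1}
\tfrac d{dt}\mathcal F_1+c_3\|\nabla^{m+2}(u,b)\|^2\lesssim\eta\|\nabla^{m+1}U\|^2 .
\end{equation}

Let $\mathcal F_2=\sum_{|\gamma|=m}\int\p^\gamma u\cdot\nabla\p^\gamma\vr\,dx$. The equations and Lemma \ref{moser} give
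\begin{align*}
\|\nabla^m\p_t\vr\|&\lesssim\|\nabla^{m+1}u\|+\eta\|\nabla^{m+1}\vr\|,\\
\|\nabla^m(\p_tu+c^2\nabla\vr)\|&\lesssim\|\nabla^{m+1}b\|+\|\nabla^{m+2}u\|+\eta\|\nabla^{m+1}U\| .
\end{align*}
In the second line we used
\[
\|\nabla^m((\rho^{-1}-1)\nabla^2u)\|\lesssim\|\vr\|_{L^\infty}\|\nabla^{m+2}u\|+\|\nabla^m\vr\|_{L^6}\|\nabla^2u\|_{L^3}.
\]
Consequently, for some $c_4>0$,
\begin{equation}\label{F2}
\tfrac d{dt}\mathcal F_2+c_4\|\nabla^{m+1}\vr\|^2\lesssim\|\nabla^{m+1}(u,b)\|^2+\|\nabla^{m+2}u\|^2 .
\end{equation}
Splitting at frequency $1$ and using \eqref{equiv}, we have
\begin{gather*}
\|\nabla^{m+1}(u,b)\|\lesssim\|\nabla^{m+2}(u,b)\|+\|\nabla^{m+1}W^\ell\|+\eta\|\nabla^{m+1}U\|,\\
|\mathcal F_2|\lesssim\|\nabla^{m+1}U\|^2+\|\nabla^mW^\ell\|^2 .
\end{gather*}
Put $\mathcal F=\mathcal F_1+c_5\mathcal F_2$. Choose $c_5$ small, and then $\eta_0$ small. By \eqref{F1} and \eqref{F2}, there is $c_6>0$ such that
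\[
\tfrac d{dt}\mathcal F+c_6\|\nabla^{m+1}U\|^2\lesssim\|\nabla^{m+1}W^\ell\|^2,\qquad \mathcal F\ge c_6\|\nabla^{m+1}U\|^2-C\|\nabla^mW^\ell\|^2 .
\]
Since $\mathcal F(0)\lesssim\mathcal I_m^2$, integration in time finishes the proof.
\end{proof}

\subsection{Closing the estimates}

\begin{proof}[Proof of Proposition \ref{main}]
Lemmas \ref{low} and \ref{high} give $\mathcal E_s\lesssim\mathcal I_s+\eta\,\mathcal E_s$ for $s=0,m$. The last term is absorbed when $\eta_0$ is small. The $L^\infty$ bound follows from \eqref{eta}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
By the local theory \cite{Kaw}, there is a unique solution with $U\in C_tH^{m+1}$ and $(u,b)\in L^2_tH^{m+2}$. It continues as long as $\|U\|_{H^{m+1}}$ stays bounded and $\rho$ stays bounded away from zero.

Let $N_0=\|U_0\|_{m,\e}$, and pass to the rescaled solution $U(\e t,\e x)$. The rescaling multiplies $\|\nabla^jU\|$ by $\e^{j-3/2}$. For the rescaled data we therefore have
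\[
\mathcal I_0\lesssim\e^{-3/2}N_0,\qquad \mathcal I_m\lesssim\e^{m-3/2}N_0,\qquad \mathcal I_0^{1-\theta}\mathcal I_m^\theta\lesssim\e^{s_*-3/2}N_0=\e^{-\alpha}N_0\le\delta_0 .
\]
At $T=0$ the left side of \eqref{assume} is $O(\delta_0)$. As long as \eqref{assume} holds, Proposition \ref{main} shows that it remains $O(\delta_0)$. If $\delta_0$ is small, continuity gives a global solution with $\mathcal E_s\le C_0\mathcal I_s$ for all times. Scaling back \eqref{control} and the bound for $Z$, and interpolating the intermediate derivatives, we obtain \eqref{bound}.
\end{proof}

\section{Optimality of the threshold}\label{s4}

We return to general $\e$. Fix an orthonormal basis $e^0,e^1,e^2$ and a vector $v\in\R^3$. Given $\ell_0,\ell_1,\ell_2\in(0,1]$ and $M\ge1$, put $a=M\e$ and
\[
U(t,x)=aV(s,y),\qquad s=at,\qquad y_j=\ell_j\,e^j\cdot(x-vt).
\]
Let $\nabla^\ell=\sum_j\ell_je^j\p_{y_j}$ be the gradient in $x$, expressed in the new variables. Then \eqref{sym} becomes
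\begin{equation}\label{resc}
\mathcal P(V):=\p_sV+\frac1a\sum_j\big(A^j(aV)-v_j\big)\nabla^\ell_jV=\frac1M\big(0,\rho^{-1}\mathcal L_1^\ell V_u,\mathcal L^\ell_2V_b\big).
\end{equation}
Here $V_u$ and $V_b$ are the velocity and magnetic components, and $\mathcal L_i^\ell$ is $\mathcal L_i$ with $\nabla^\ell$ in place of $\nabla$. In this section, norms of $V$ are taken in the variable $y$. With $J=a(\ell_0\ell_1\ell_2)^{-1/2}$ we have
\begin{equation}\label{back}
\|U\|_{H^{m+1}}\lesssim J\|V\|_{H^{m+1}},\qquad \|\nabla U\|\ge J\ell_j\|\p_{y_j}V\| .
\end{equation}

\subsection{Stability of approximate solutions}

\begin{lemm}\label{approx}
Given $R_0,s_1>0$ and $\varsigma\in(0,1)$, there is $\varsigma_0>0$, independent of the $\ell_j$, with the following property. Suppose that $V(0)\in H^\infty$, $V^{\rm ap}\in C^1([0,s_1];H^4)$, and
\begin{gather*}
\|V(0)\|_{H^4}+\sup_s\|V^{\rm ap}\|_{H^4}\le R_0,\\
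a+M^{-1}+\|V(0)-V^{\rm ap}(0)\|+\sup_s\|\mathcal P(V^{\rm ap})\|\le\varsigma_0 .
\end{gather*}
Then the solution of \eqref{resc} is smooth on $[0,s_1]$, and $\sup_s\|V-V^{\rm ap}\|_{H^3}\le\varsigma$.
\end{lemm}

\begin{proof}
We work on a time interval on which $\|V-V^{\rm ap}\|_{H^3}\le1$ and $\|V\|_{H^4}\le2R_1$. The number $R_1\ge R_0$ is chosen below, and we require $aR_1$ to be small. On this interval $\|V\|_{W^{1,\infty}}\lesssim R_0+1$.

The singular factor $1/a$ disappears whenever a coefficient is differentiated. Indeed,
\[
|\p_sS(aV)|+a^{-1}\big|\nabla_y\big(S(aV)(A^j(aV)-v_j)\big)\big|\lesssim|\nabla_yV| .
\]
For $|\gamma|\le4$, Lemma \ref{moser} gives
\begin{gather*}
a^{-1}\|[\p^\gamma,A^j(aV)]\nabla_j^\ell V\|\lesssim\|\nabla_yV\|_{L^\infty}\|V\|_{H^4},\\
\|[\p^\gamma,\rho^{-1}]\mathcal L_1^\ell V_u\|\lesssim aR_1\|\nabla^\ell V_u\|_{H^4}.
\end{gather*}
The second commutator is absorbed by the dissipation, up to a term $C\|V\|_{H^4}^2$. The symmetric energy estimate thus yields $\|V(s)\|_{H^4}\le CR_0e^{C(R_0+1)s_1}$, with $C$ independent of $R_1$. We take this bound as $R_1$.

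The right side of \eqref{resc} is now $O(R_1/M)$ in $L^2$. The difference $V-V^{\rm ap}$ solves a linear system with the same principal part as $\mathcal P(V)$. Its source is bounded in $L^2$ by $C(R_1)(\|V-V^{\rm ap}\|+\varsigma_0)$. The same energy estimate gives $\|V-V^{\rm ap}\|\le C(R_1,s_1)\,\varsigma_0$. Interpolating with the $H^4$ bound, we get $\|V-V^{\rm ap}\|_{H^3}\le\varsigma$ for small $\varsigma_0$. Both assumptions are improved, so they hold on $[0,s_1]$.
\end{proof}

\subsection{Steepening of slow waves}

\begin{proof}[Proof of Theorem \ref{thm2} for $B^*=e_3$]
\emph{Step 1: The direction.} Let $n$ be a unit vector at the angle $\vt_*$ from $e_3$ if $c\ne1$, and at the angle $\pi/4$ if $c=1$. Let $\omega(\xi)=|\xi|p_-$, which is an odd function, and let $v=\nabla\omega(n)$. Take $e^0=n$, take $e^1$ in the plane spanned by $n$ and $e_3$, and take $e^2$ orthogonal to that plane. Set
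\[
\ell_0=1,\qquad \ell_2=\e^{1/2},\qquad \ell_1=\e^{1/3}\ \text{ if } c\ne1,\qquad \ell_1=\e^{1/2}\ \text{ if } c=1 .
\]
Then $J=M\e^{\alpha_*}$.

Let $\Xi$ be the variable dual to $y$, and put $\xi(\Xi)=\sum_j\ell_j\Xi_je^j$. The function $\omega(\xi)-v\cdot\xi$ vanishes to second order on the line $\R n\setminus\{0\}$, and it is even in $\Xi_2$. If $c\neq1$, its second derivative in the direction $e^1$ also vanishes there, because $\kappa(\vt_*)=0$. Hence, for each fixed $\iota>0$ and all small $\e$,
\begin{equation}\label{flat}
|\omega(\xi)-v\cdot\xi|\le C_\iota\,\e\qquad\text{on }\ \Omega_\iota=\{|\Xi_0|\ge\iota,\ |\Xi|\le1/\iota\}.
\end{equation}

\emph{Step 2: Genuine nonlinearity.} By \eqref{quartic}, we have $0<\omega(n)<n_3$, and $\omega(n)$ is a simple eigenvalue of $H(n)$. Near the line $\R n$, choose a smooth, real, even unit eigenvector $r(\xi)$ that is homogeneous of degree zero, and write $r=r(n)$. Put
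\[
\zeta=\frac d{dz}\Big|_{z=0}\sum_jn_jA^j(zr)\,r,\qquad \Gamma=r\cdot\zeta .
\]
We claim that $\Gamma\ne0$.

The number $\Gamma$ is the derivative, in the direction $r$, of the corresponding eigenvalue of $\sum n_jA^j(U)$. Let $B_n$ and $B_t$ be the components of $B$ along $n$ and orthogonal to $n$. That eigenvalue is $u\cdot n+\sqrt\mu$, where
\begin{equation}\label{mu}
(\mu-P'(\rho))(\mu-B_n^2/\rho)=\mu|B_t|^2/\rho .
\end{equation}
At $U=0$ put $g_1=\mu-c^2$ and $g_2=\mu-B_n^2$. Then $g_2<0$, and $g_1g_2=\mu|B_t|^2>0$, so $g_1<0$ as well.

Rescale $r$ so that the density varies at unit rate. The eigenvector equations show that $u\cdot n$, $B_n$ and $B_t$ vary at the rates $\sqrt\mu$, $0$ and $\mu B_t/g_2$. So $|B_t|^2$ varies at the rate $2g_1$. Differentiating \eqref{mu} gives
\[
\dot\mu\,(g_1+g_2-|B_t|^2)=P''(1)g_2+\mu g_1 .
\]
Thus $\Gamma$ is a nonzero multiple of
\[
\sqrt\mu+\frac{\dot\mu}{2\sqrt\mu}=\frac{3\mu g_1+(2c^2+P''(1))g_2}{2\sqrt\mu\,(g_1+g_2-|B_t|^2)}>0 .
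\]
This proves the claim. Since $\zeta-\Gamma r$ is orthogonal to $r$, there is a vector $r^\sharp$ with
\begin{equation}\label{corr}
2(H(n)-\omega(n))\,r^\sharp+\zeta-\Gamma r=0 .
\end{equation}

\emph{Step 3: The profile.} Choose $f_0\in C_c^\infty(\R^3)$ such that $\Gamma\p_{y_0}f_0\ge-1$, with equality on a nonempty open set. The solution of
\[
\p_sf+\Gamma f\,\p_{y_0}f=0,\qquad f(0)=f_0,
\]
is smooth and compactly supported for $s<1$. By the method of characteristics,
\[
\|\p_{y_0}f(s)\|^2=\int\frac{(\p_{y_0}f_0)^2}{1+s\Gamma\p_{y_0}f_0}\,dy\longrightarrow\infty\qquad\text{as }s\uparrow1 .
\]
Fix $s_1<1$ with $\|\p_{y_0}f(s_1)\|\ge L'\|f_0\|_{H^{m+1}}$, where $L'$ is a large multiple of $L$.

\emph{Step 4: The approximate solution.} Let $f^\iota=\one_{\Omega_\iota}(D_y)f$, and define
\[
V^{\rm ap}=r(\xi(D_y))f^\iota+a\,r^\sharp f^2,\qquad V(0)=r(\xi(D_y))f^\iota(0).
\]
These functions are real, and the magnetic component of $V(0)$ is divergence free with respect to $\nabla^\ell$. Their $H^4$ norms are bounded independently of $\iota$, $M$ and $\e$ when $a\le1$. Also $\|V(0)\|_{H^{m+1}}\le\|f_0\|_{H^{m+1}}$.

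Let $\e\to0$ with $\iota$ and $M$ fixed. Then $a\to0$, $\nabla^\ell\to n\p_{y_0}$, and $V^{\rm ap}\to rf^\iota$ in $C^1([0,s_1];H^4)$. The singular linear part of $\mathcal P$ is the multiplier $ia^{-1}(H(\xi)-v\cdot\xi)$. By \eqref{flat}, it maps $r(\xi(D_y))f^\iota$ to a function of size $O(C_\iota/M)$ in $L^2$. Since $v\cdot n=\omega(n)$, it maps $ar^\sharp f^2$ to a function converging to $(H(n)-\omega(n))r^\sharp\p_{y_0}(f^2)$. Therefore
\[
\limsup_{\e\to0}\,\sup_s\|\mathcal P(V^{\rm ap})\|\le\frac{C_\iota}M+\sup_s\big\|r\,\p_sf^\iota+\zeta f^\iota\p_{y_0}f^\iota+2(H(n)-\omega(n))r^\sharp f\p_{y_0}f\big\| .
\]
The last term tends to zero as $\iota\to0$, by the Burgers equation and \eqref{corr}.

Choose $\iota$ small, then $M$ large, and then take any sufficiently small $\e$. Lemma \ref{approx} shows that the solution is smooth on $[0,s_1]$ and that $\|\p_{y_0}V(s_1)\|\ge\frac12\|\p_{y_0}f(s_1)\|$. By \eqref{back}, with $T_\e=s_1/(M\e)$,
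\[
\|U_0\|_{H^{m+1}}\lesssim M\e^{\alpha_*}\|f_0\|_{H^{m+1}},\qquad \|\nabla U(T_\e)\|\ge\tfrac12L'\,M\e^{\alpha_*}\|f_0\|_{H^{m+1}} .
\]
This proves the theorem for $B^*=e_3$.
\end{proof}

\subsection{The case without a background field}

\begin{proof}[Proof of Theorem \ref{thm2} for $B^*=0$]
Use the standard basis, with coordinates $y=(y_1,y_2,y_3)$. Take $v=0$ and the scaling factors $(1,1,\ell)$, so that $J=M\e\ell^{-1/2}$. Fix nonzero functions $\psi\in C_c^\infty(\R)$ and $g\in C_c^\infty(0,\infty)$, and set
\[
\mathsf v=\psi(y_3)\,g(|y_h|)\,(-y_2,y_1),\qquad \pi=-\psi(y_3)^2\int_{|y_h|}^\infty z\,g(z)^2\,dz .
\]
Then $\nabla_h\cdot\mathsf v=0$ and $\mathsf v\cdot\nabla_h\mathsf v+\nabla_h\pi=0$.

Let $f$ solve $\p_sf+\mathsf v\cdot\nabla_hf=0$. Choose $f(0)\in C_c^\infty$ with a nonzero angular derivative at some point where $\psi g'\ne0$. The differential rotation makes $\|\nabla_hf(s)\|$ grow linearly in $s$. Fix $s_1$ such that $\|\nabla_hf(s_1)\|$ is a large multiple of $L\|(\mathsf v,f(0))\|_{H^{m+1}}$.

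Let $\mathbb P^\ell$ be the Leray projection associated with $\nabla^\ell$, and define
\[
V^{\rm ap}=\big(a\pi/c,\ \mathbb P^\ell(\mathsf v,f),\ 0\big),\qquad V(0)=\big(0,\ \mathbb P^\ell(\mathsf v,f(0)),\ 0\big).
\]
The singular linear part of $\mathcal P$ maps $V^{\rm ap}$ to $(0,\nabla^\ell\pi,0)$. By dominated convergence on the Fourier side, $\mathbb P^\ell(\mathsf v,f)\to(\mathsf v,f)$ in $C^1([0,s_1];H^4)$ as $\ell\to0$. Hence $\sup_s\|\mathcal P(V^{\rm ap})\|$ tends to zero if we let $a\to0$ and then $\ell\to0$.

Fix $\ell$ small and $M$ large. For all small $\e$, Lemma \ref{approx} and \eqref{back} give the conclusion as before.
\end{proof}

\appendix
\section{Auxiliary inequalities}

The following product, commutator and composition estimates are standard consequences of the Gagliardo--Nirenberg inequalities; see \cite{KM,Maj}.

\begin{lemm}\label{moser}
Let $j\ge1$ be an integer and $|\gamma|=j$. Let $1/p=1/p_1+1/p_2=1/p_3+1/p_4$, with $1<p,p_1,p_4<\infty$. Then
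\begin{gather*}
\|\nabla^j(f_1f_2)\|_{L^p}\lesssim\|\nabla^jf_1\|_{L^{p_1}}\|f_2\|_{L^{p_2}}+\|f_1\|_{L^{p_3}}\|\nabla^jf_2\|_{L^{p_4}},\\
\|[\p^\gamma,f_1]f_2\|\lesssim\|\nabla f_1\|_{L^\infty}\|\nabla^{j-1}f_2\|+\|\nabla^jf_1\|\,\|f_2\|_{L^\infty}.
\end{gather*}
If $g$ is smooth near the origin, $g(0)=0$, and $\|f\|_{L^\infty}$ is small, then
\[
\|\nabla^jg(f)\|_{L^p}\lesssim\|\nabla^jf\|_{L^p},\qquad \|\nabla^j(g(f)\nabla f)\|\lesssim\|f\|_{L^\infty}\|\nabla^{j+1}f\| .
\]
\end{lemm}

\begin{lemm}\label{alg}
\begin{enumerate}
\item[(i)] The members of a semialgebraic family of subsets of $\R$ have a uniformly bounded number of connected components. The members of a semialgebraic family of functions of one variable have a uniformly bounded number of intervals of monotonicity.
\item[(ii)] If $j\ge1$ and $|\phi^{(j)}|\ge N$ on an interval $\mathsf I$, then $\int_{\mathsf I}\la\phi\ra^{-2}\le C_jN^{-1/j}$.
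\end{enumerate}
\end{lemm}

For (i), see \cite[Chapter 3]{vdD}. It applies in Section \ref{s3} because the branches are semialgebraic in $\xi$, and the functions in Lemma \ref{disp} are semialgebraic in $\tan(\vt/2)$, jointly with all parameters. Part (ii) follows from the sublevel set estimate $|\{|\phi|\le z\}\cap\mathsf I|\le C_j(z/N)^{1/j}$; see \cite{CCW}.

\end{document}
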